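\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\fh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Hr}{H^{\rm ren}}
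\newcommand{\Hv}{H_{\rm vH}}

\begin{document}

\title{Asymptotic completeness of Rayleigh scattering at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness below the ionization threshold for a particle system coupled to a massless quantized field. We assume no bound on the number of photons, no Fermi Golden Rule and no smallness of the coupling. The result holds for the standard model of non-relativistic quantum electrodynamics, and for linear couplings of order $|k|^\mu$ in the optimal range $\mu>-1/2$. For the latter we deduce the uniform photon number bound conjectured by Faupin and Sigal. For the Nelson model, where $\mu=-1/2$, we prove completeness of modified wave operators.
\end{abstract}

\maketitle

\section{Introduction}

An atom with too little energy to be ionized should radiate and then settle in a bound state. In this paper we prove that it does so, for massless photons and any strength of the interaction.

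\medskip
\noindent\textbf{Model.} States are vectors in $\cH=\cH_p\otimes\cF$. Here $\cH_p$ is a separable Hilbert space, and $\cF=\Gamma(\fh)$ is the bosonic Fock space, with vacuum $\Om$, over $\fh=L^2(\R^3)$ or, for transverse photons, $L^2(\R^3\times\{1,2\})$. Let $\om=|k|$, $H_f=\dG(\om)$, $N=\dG(1)$ and
\[
\phi(g)=\int\big(g(k)^*\otimes a(k)+g(k)\otimes a^*(k)\big)\,dk,\qquad W(h)=e^{i\phi(h)}\quad(h\in\fh).
\]
We consider three Hamiltonians.

\smallskip
(L) \emph{Linear coupling.} Let $H=H_p+H_f+\phi(g)$, with $H_p$ self-adjoint and bounded below. We assume that there are $\mu>-1/2$, $\Sigma\in(-\infty,\infty]$ and a bounded, positive, injective operator $\eta$ on $\cH_p$ with the following properties. The functions $g\eta^2$ and $\eta^2g$ are weakly $C^2$ for $k\ne0$, and for $|\alpha|\le2$ and all $m$,
\begin{equation}\label{g}
\|g(k)\|+|k|^{|\alpha|}\big(\|\p^\alpha(g\eta^2)(k)\|+\|\p^\alpha(\eta^2g)(k)\|\big)\le C_m|k|^\mu\lan k\ran^{-m}.
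\end{equation}
Moreover,
\begin{equation}\label{eta}
\eta^{-2}\one(H\le E)\ \text{ is bounded for }E<\Sigma,\qquad \eta(H_p+i)^{-1}\ \text{ is compact}.
\end{equation}
This covers the spin-boson model ($\eta=1$, $\Sigma=\infty$) and an electron with coupling $|k|^\mu\kappa(|k|)e^{ik\cdot x}$, where $\eta=\lan x\ran^{-1}$. Throughout, $\kappa$ is a real Schwartz function of arbitrary size. It contains both the coupling constant and the ultraviolet cutoff.

\smallskip
(QED) \emph{The standard model.} Let $\cH_p=\bigwedge^nL^2(\R^3;\C^2)$, $X=(x_1,\dots,x_n)$, $p_j=-i\nabla_{x_j}$ and
\[
H=\sum_{j=1}^n\big[(p_j+A(x_j))^2+\vec\sigma_j\cdot\operatorname{curl}A(x_j)\big]+V(X)+H_f .
\]
Here $A(x)=\phi(G_x)$ and $G_x(k,\lambda)=\kappa(|k|)|k|^{-1/2}\varepsilon_\lambda(k/|k|)e^{-ik\cdot x}$, with real polarization vectors $\varepsilon_\lambda$. The potential $V$ is real, permutation symmetric and infinitesimally $\Delta$-bounded. The Coulomb potential of an atom or a molecule is an example.

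\smallskip
(N) \emph{The Nelson model.} Let $\cH_p=L^2(\R^{3n})$ and $H=-\Delta+V+H_f+\phi(g)$, with $V$ as above and $g=\kappa(|k|)|k|^{-1/2}\sum_je^{-ik\cdot x_j}$.

\smallskip
We use two known facts about (QED) and (N), both valid at any coupling. First, $H$ is self-adjoint and bounded below on $D(-\Delta+H_f)$. For (QED) this is proved in \cite{Hi,HH}. Second, define the ionization threshold by
\[
\Sigma=\lim_{R\to\infty}\inf\big\{\lan u,Hu\ran:\ u\in D(H),\ \|u\|=1,\ u(X)=0\text{ for }|X|<R\big\}.
\]
Then, by \cite[Theorem 1]{Gr},
\begin{equation}\label{exp}
\|e^{\beta|X|}\one(H\le E)\|<\infty\qquad\text{if }E+\beta^2<\Sigma .
\end{equation}

\medskip
\noindent\textbf{Problem.} Put $\cH_\Sigma=\Ran\one(H<\Sigma)$. Write $\psi_t=e^{-itH}\psi$ for $\psi\in\cH$ and $h_t=e^{-it\om}h$ for $h\in\fh$. If $H\Phi=E\Phi$ and $E<\Sigma$, the wave operator $\Om^+_\Phi:\cF\to\cH$ is determined by
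\begin{equation}\label{wave}
\Om^+_\Phi W(h)\Om=\lim_{t\to\infty}e^{it(H-E)}W(h_t)\Phi,\qquad h\in\fh .
\end{equation}
For (L) and (QED) these operators exist, and
\begin{equation}\label{iso}
(\Om^+_\Phi)^*\Om^+_{\Phi'}=\lan\Phi,\Phi'\ran\one,\qquad e^{-itH}\Om^+_\Phi=\Om^+_\Phi e^{-it(E+H_f)}.
\end{equation}
See \cite{DG1,FGS1,GZ} and Lemma \ref{lem:wave}. \emph{Asymptotic completeness} is the assertion that their ranges exhaust $\cH_\Sigma$.

Completeness is known for the harmonic oscillator in the dipole approximation and its small perturbations \cite{Ar1,Sp}. It is also known for massive bosons and in the presence of an infrared cutoff \cite{DG1,FGS2}. For confined massless Nelson models, G\'erard \cite{Ge} obtained partial results on subspaces defined by propagation properties. Faupin and Sigal \cite{FS1} proved completeness for linear couplings with $\mu>0$, at small coupling and under the Fermi Golden Rule, \emph{assuming} that
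\begin{equation}\label{npb}
\sup_{t\ge0}\|N^{1/2}\psi_t\|\lesssim\|N^{1/2}\psi\|+\|\psi\|
\end{equation}
for all $\psi\in D(N^{1/2})$. They conjectured that such a bound holds on a dense set. In \cite{FS2} they extended this conditional result to non-relativistic QED. De Roeck and Kupiainen \cite{DRK} established uniform photon bounds for weakly coupled spin-boson models satisfying the Fermi Golden Rule. This led to unconditional completeness for those models \cite{DGK,FS2}. To our knowledge, these are the strongest results to date.

\medskip
\noindent\textbf{Results.} Set $\Phi\otimes_s a^*(h_1)\cdots a^*(h_m)\Om:=a^*(h_1)\cdots a^*(h_m)\Phi$.

\begin{theorem}[Asymptotic completeness]\label{thm:ac}
Let $H$ be given by {\rm(L)} or {\rm(QED)}. Let $(\Phi_j)$ be a maximal orthonormal family of eigenvectors of $H$ with eigenvalues $E_j<\Sigma$. Then
\begin{equation}\label{AC}
\cH_\Sigma=\bigoplus_j\Om^+_{\Phi_j}\Ran\one(E_j+H_f<\Sigma).
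\end{equation}
Moreover, for all $\psi\in\cH_\Sigma$ and $\e>0$ there are finitely many $\Xi_j\in\cF$, each with finitely many photons, such that
\begin{equation}\label{AC2}
\limsup_{t\to\infty}\Big\|\psi_t-\sum_je^{-itE_j}\Phi_j\otimes_se^{-itH_f}\Xi_j\Big\|\le\e .
\end{equation}
\end{theorem}

The conjecture of \cite{FS1} turns out to be a consequence of completeness.

\begin{theorem}[Photon number bound]\label{thm:N}
For {\rm(L)}, the vectors $\psi\in\cH_\Sigma$ with $\sup_{t\ge0}\|N^{1/2}\psi_t\|<\infty$ are dense in $\cH_\Sigma$.
\end{theorem}

For (N) the free evolution has to be modified. Let $g_0=n\kappa|k|^{-1/2}$ and $z=g_0/\om$, so that $z\notin\fh$ when $\kappa(0)\neq0$. Following \cite{Ar2,DG2}, put
\begin{align*}
\Hv&=H_f+\phi(g_0)+\|\om^{1/2}z\|^2,\qquad Y(t)=e^{-it\Hv}e^{itH_f},\\
\Hr&=-\Delta+V+H_f+\phi(g-g_0)-2\operatorname{Re}\lan g,z\ran+\|\om^{1/2}z\|^2 .
\end{align*}

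\begin{theorem}[Infrared singular coupling]\label{thm:nelson}
Let $H$ be given by {\rm(N)}. Let $(\Phi_j)$ be a maximal orthonormal family of eigenvectors of $\Hr$ with eigenvalues $E_j<\Sigma$. Then the limits
\[
\Om^{\rm mod}_jW(h)\Om=\lim_{t\to\infty}e^{it(H-E_j)}Y(t)W(h_t)\Phi_j
\]
exist and define isometries $\cF\to\cH$ with orthogonal ranges. They intertwine $E_j+\Hv$ with $H$, and
\[
\cH_\Sigma=\bigoplus_j\Om^{\rm mod}_j\Ran\one(E_j+\Hv<\Sigma).
\]
\end{theorem}

\noindent\textbf{Remarks.}

1) The range $\mu>-1/2$ is optimal. The operator $\Hv$ has the form (L) with $\cH_p=\C$ and $\mu=-1/2$, and it has no eigenvectors if $\kappa(0)\ne0$ \cite{De}.

2) In \cite{FS1}, the weight in \eqref{g} is written on one side only, and the compactness in \eqref{eta} is not listed. Our conditions hold in the examples given there. Compactness cannot simply be dropped: take $g=0$, $\eta=1$ and $H_p$ with continuous spectrum.

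3) The same proofs apply as $t\to-\infty$. Thus, for (L) and (QED), the scattering operator is unitary below $\Sigma$. By \eqref{AC}, $H$ has no singular continuous spectrum there.

4) Excited, degenerate and accumulating eigenvalues are all allowed. We obtain no rate of convergence, and we do not prove \eqref{npb} for every $\psi\in D(N^{1/2})$.

\medskip
\noindent\textbf{Approach and organization of the paper.} In Section \ref{sec:rad} we add photons of negative frequency, as in \cite{JP,Ge}. The free evolution then becomes translation in a variable $y\in\R$, and the atom sits near $y=0$.

In Section \ref{sec:first} we show that, on time average, the photon density near the atom is dominated by an integrable function of $y$. This needs only the sublinear growth of $N$, which is known from \cite{Ge}. In Section \ref{sec:second} we prove a form of Huygens' principle: photons beyond $y=R$ decouple from the rest of the system, uniformly in time, with an error that vanishes as $R\to\infty$.

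Theorem \ref{thm:ac} is proved in Section \ref{sec:ac}. By the first estimate, time averages of the state converge locally, along a subsequence, to a density matrix $\rho$. By the second, $\rho$ is stationary, hence a mixture $\sum p_j|\Phi_j\ran\lan\Phi_j|$ of bound states. The second estimate also gives $p_j\le\|(\Om^+_{\Phi_j})^*\psi\|^2$. Since $\sum p_j=1$, completeness follows. The time averaging is the classical Krylov--Bogolyubov device. Compactness of reduced density matrices and partial inner products with the ground state were used in \cite{DGK}, where the input came from a cluster expansion.

Section \ref{sec:other} contains the proofs of Theorems \ref{thm:N} and \ref{thm:nelson}. A gauge transformation and two technical lemmas are deferred to the appendices.

\medskip
\noindent\textbf{Notations.} We write $\lan x\ran=(1+|x|^2)^{1/2}$. Constants in $\lesssim$ may depend on $H$ and on the vectors under consideration, unless norms of the latter are displayed. They never depend on times or radii unless this is stated. For $u\in D(N^{1/2})$, $\ba u\in\fh\otimes\cH$ is the function $k\mapsto a(k)u$. Thus $\|q\ba u\|^2=\lan u,\dG(q)u\ran$ for every orthogonal projection $q$ on $\fh$.

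\section{The radial representation}\label{sec:rad}

\subsection{Coupling functions}
Let $S=S^2$ or $S^2\times\{1,2\}$. The map $h\mapsto\om h(\om\sigma)$ identifies $\fh$ with $L^2(\R_+\times S,d\om\,d\sigma)$. We view this as a subspace of $\fh^e=L^2(\R\times S)$. Then $\cH$ is the subspace of $\cH^e=\cH_p\otimes\Gamma(\fh^e)$ with no photons of negative frequency. We extend $N$ and $H_f=\dG(\om)$ to $\cH^e$, but not $H$. Put
\[
\check h(y,\sigma)=(2\pi)^{-1/2}\int e^{i\om y}h(\om,\sigma)\,d\om .
\]
Then $\check h_t(y)=\check h(y-t)$. Let $\one_{<r}$ and $\one_{>r}$ be the projections onto $\{y<r\}$ and $\{y>r\}$. They give a factorization
\[
\cH^e=\cH_{<r}\otimes\cF_{>r},\qquad\cH_{<r}=\cH_p\otimes\Gamma(\one_{<r}\fh^e),\quad\cF_{>r}=\Gamma(\one_{>r}\fh^e).
\]
Let $\fh_0\subset\fh$ be the algebraic tensor product of $C_0^\infty(0,\infty)$ and $L^2(S)$.

A coupling function is a family $f(\om,\sigma)$ of bounded operators from a Hilbert space $\cK$, usually $\cH_p$, to $\cH_p$. We write $\tn f$ for its norm as an operator $\cK\to\fh^e\otimes\cH_p$. By Plancherel's theorem, this norm can be computed in either $\om$ or $y$. Put $\tn f_\om=\tn f+\tn{\,|\om|^{-1/2}f}$. For $u\in\cH$ we have the standard bounds
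\begin{equation}\label{std}
\begin{gathered}
\|\phi(f)u\|\lesssim\tn f\,\|(N+1)^{1/2}u\|,\qquad\|\phi(f)u\|\lesssim\tn f_\om\|(H_f+1)^{1/2}u\|,\\
\|\phi(f)\phi(f')u\|\lesssim\tn f_\om\tn{f'}_\om\|(H_f+1)u\|.
\end{gathered}
\end{equation}
The last one is used only for scalar functions of $X$.

We call $f$ a \emph{symbol of order} $\nu>0$ if it is Bochner measurable, vanishes for $\om\le0$, is weakly $C^2$ in $\om>0$, and satisfies
\[
\|\p_\om^jf(\om,\sigma)\|\le C_m\om^{\nu-j}\lan\om\ran^{-m}\qquad\text{for }j\le2\text{ and all }m.
\]
It is then also a symbol of every smaller positive order. Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$, and let $\chi_r(y)=\chi(y/r)$. For $r\ge1$, define the \emph{tail} $f_r$ of $f$ by
\[
\check f_r=\p_y(\chi_r\check F),\qquad F=f/(i\om).
\]
Since $\p_y\check F=\check f$, the tail is supported in $y\ge r/2$, and $f-f_r$ is supported in $y\le r$.

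\begin{lemma}\label{lem:tail}
If $f$ is a symbol of order $\nu\in(0,1)$, then
\begin{equation}\label{decay}
\|\check f(y,\sigma)\|\lesssim\lan y\ran^{-1-\nu},\qquad\|\check F(y,\sigma)\|\lesssim\lan y\ran^{-\nu}.
\end{equation}
If in addition $\nu>1/2$, then
\begin{equation}\label{tail}
\tn{f_r}\lesssim r^{-1/2-\nu},\qquad\tn{f_r}_\om\lesssim r^{-\nu},\qquad\tn{y^2\p_y\check f_r}\lesssim1 .
\end{equation}
If $f$ is a symbol of order $3/2$, then $\tn{f_r}_\om\lesssim r^{-9/8}$.
\end{lemma}

\begin{proof}
For $|y|>1$, split $f$ smoothly at $\om\sim|y|^{-1}$. The low part has $L^1$ norm $O(|y|^{-1-\nu})$. The second derivative of the high part has $L^1$ norm $O(|y|^{1-\nu})$. Two integrations by parts give the first bound in \eqref{decay}. The second follows by integration in $y$, since $F$ is integrable and so $\check F$ vanishes at $\pm\infty$.

Let $\nu>1/2$. From $\check f_r=\chi_r\check f+\chi_r'\check F$ we get the first bound in \eqref{tail}. The second follows from $\tn{\om^{-1}f_r}=\tn{\chi_r\check F}\lesssim r^{1/2-\nu}$ and
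\begin{equation}\label{interp}
\tn{\,|\om|^{-1/2}f_r}^2\le\tn{f_r}\,\tn{\om^{-1}f_r}.
\end{equation}
For the third, write $\p_y\check f_r=\chi_r\p_y\check f+2\chi_r'\check f+\chi_r''\check F$. We have $\tn{y^2\p_y\check f}=\tn{\p_\om^2(\om f)}<\infty$. The other two terms contribute $O(r^{1/2-\nu})$.

If $f$ has order $3/2$, it also has order $3/4$, so $\tn{f_r}\lesssim r^{-5/4}$. Moreover $F$ has order $1/2$, so $\tn{\chi_r\check F}\lesssim r^{-1}$. Now apply \eqref{interp}.
\end{proof}

\subsection{Two classes of Hamiltonians}
In case (L), $g\eta^2$ and $\eta^2g$ are symbols of order
\[
\nu:=\min(1+\mu,3/4)>1/2 .
\]
They are Bochner measurable because they are norm continuous for $k\neq0$. Also $D(H)=D(H_p)\cap D(H_f)$, by \eqref{std}.

In Appendix \ref{app:PF} we show that (QED) is unitarily equivalent to a Hamiltonian of the following class, which also contains $\Hr$.

\smallskip
(Q) $\cH_p$ is $L^2(\R^{3n};\C^d)$ or its antisymmetric subspace, and
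\[
H=\sum_{l=1}^{3n}\Pi_l^2+\phi(G_0)+V+H_f,\qquad\Pi_l=-i\p_l+b_l+\phi(G_l),
\]
is self-adjoint and bounded below on $D(H_0)$, where $H_0=-\Delta+H_f$. The data satisfy these conditions.
\begin{itemize}
\item $V(X)$ is Hermitian and $\Delta$-bounded. The $b_l(X)$ are real and bounded, with bounded gradients.
\item $G_0$ is a matrix function of $(X,k)$, and $G_l$, $l\ge1$, are scalar functions of $(X,k)$.
\item For $f=G_0$, $G_l$ and $\p_lG_l$, we have $\tn f_\om<\infty$, and $\lan X\ran^{-2}f$ is a symbol of order $3/2$.
\item $\lan X\ran^m\one(H\le E)$ is bounded for all $m$ and all $E<\Sigma$.
\end{itemize}
In this case we put $\eta=\lan X\ran^{-1}$, $H_p=-\Delta$ and $\nu=3/4$.

\smallskip
Until the end of Section \ref{sec:ac}, $H$ is of class (L) or (Q). Call $u\in\cH$ \emph{localized} if its spectral measure for $H$ has compact support and $\sup_t\|\eta^{-m}u_t\|<\infty$. Here $m=2$ in case (L), and $m$ is arbitrary in case (Q). Every vector in $\Ran\one(H\le E)$, $E<\Sigma$, is localized. In case (Q), Lemma \ref{lem:weight} shows that localized vectors satisfy
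\begin{equation}\label{weight}
\sup_t\|(H_0+1)\lan X\ran^mu_t\|<\infty\qquad\text{for all }m .
\end{equation}
Let $\cD$ be the set of localized vectors in $D(N^{1/2})$.

\subsection{The field equation}
Define a bounded map $J:D(H)\to\fh\otimes\cH$ by
\[
J=g\quad\text{in case (L)},\qquad J=G_0+\sum_l(2G_l\Pi_l-i\p_lG_l)\quad\text{in case (Q)}.
\]

\begin{lemma}\label{lem:eq}
If $v\in D(H)\cap D(N^{1/2})$, then $v_t\in D(N^{1/2})$ and
\begin{equation}\label{pull}
\ba v_t=e^{-it(H+\om)}\ba v-i\int_0^te^{-is(H+\om)}Jv_{t-s}\,ds .
\end{equation}
The set $\cD\cap\cH_\Sigma$ is dense in $\cH_\Sigma$. If $\psi$ is localized, then
\begin{equation}\label{J}
J\psi_t=f\,w(t),\qquad\sup_t\|w(t)\|_{\cK\otimes\cF}<\infty,
\end{equation}
where $f$ is a fixed symbol of order $\nu$.
\end{lemma}

\begin{proof}
For $h\in\fh_0$ and $u,v\in D(H)$, the commutation relations give
\[
\lan a^*(h)u,Hv\ran-\lan Hu,a(h)v\ran=\lan u,a(\om h)v\ran+\lan h\otimes u,Jv\ran ,
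\]
first on a core and then by continuity. Hence $\frac d{dt}\lan u_t,a(h_t)v_t\ran=-i\lan h_t\otimes u_t,Jv_t\ran$. Integration gives \eqref{pull} tested against $h\otimes u$. The right side of \eqref{pull} belongs to $\fh\otimes\cH$. Summing over an orthonormal basis of $\fh$ contained in $\fh_0$ therefore shows that $v_t\in D(N^{1/2})$, and that \eqref{pull} holds.

In particular, $\|N^{1/2}v_t\|\lesssim\lan t\ran$. By Fourier inversion, $\varphi(H)v\in\cD$ for $\varphi\in C_0^\infty(-\infty,\Sigma)$. Such vectors are dense in $\cH_\Sigma$.

For \eqref{J}, in case (L) take $f=g\eta^2$ and $w(t)=\eta^{-2}\psi_t$. In case (Q) take $w(t)=\lan X\ran^2(\psi_t,\Pi_1\psi_t,\dots,\Pi_{3n}\psi_t)$, which is bounded by \eqref{weight}. Let $f$ be the row of coefficients of $J$, multiplied by $\lan X\ran^{-2}$ and followed by the projection onto $\cH_p$.
\end{proof}

\section{The first propagation estimate}\label{sec:first}

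Fix $\psi\in\cD$. Let $\xi_t(y)\in L^2(S;\cH)$ be the $y$-representation of $\ba\psi_t$, so that $\|\xi_t(y)\|^2$ is the photon density. By \eqref{pull} and \eqref{J}, for $\tau\ge0$,
\begin{equation}\label{transport}
\xi_{t+\tau}(y+\tau)=e^{-i\tau H}\xi_t(y)-i\int_0^\tau e^{-isH}\check f(y+\tau-s)\,w(t+\tau-s)\,ds .
\end{equation}

\begin{proposition}\label{prop:first}
Let $\psi\in\cD$.

{\rm(i)} $\|N^{1/2}\psi_t\|^2\lesssim\lan t\ran^{2/3}$ for $t\ge0$.

{\rm(ii)} For $T\ge1$ and almost every $y>0$,
\[
\frac1T\int_0^T\|\xi_t(y)\|^2dt\lesssim T^{-1/3}+\lan y\ran^{-2\nu}.
\]

{\rm(iii)} For each $R\geq1$, $\limsup_{t\to\infty}\|\one_{<R}\ba\psi_t\|<\infty$. For each $\e>0$ there is a finite rank projection $q\le\one_{<R}$ such that $\limsup_{t\to\infty}\|(\one_{<R}-q)\ba\psi_t\|\le\e$.
\end{proposition}

\begin{proof}
(i) We have $\|\one_{\om\ge\e}\ba\psi_t\|\le\e^{-1/2}\|H_f^{1/2}\psi_t\|\lesssim\e^{-1/2}$. For $\e\le1$ we have $\tn{\one_{\om<\e}f}\lesssim\e^{\nu+1/2}\le\e$, so \eqref{pull} gives $\|\one_{\om<\e}\ba\psi_t\|\lesssim1+t\e$. Take $\e=\lan t\ran^{-2/3}$.

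(ii) Use \eqref{transport} with $\tau=T-t$, together with \eqref{decay}. For $y>0$ this gives
\[
\|\xi_t(y)\|\le\|\xi_T(y+T-t)\|+C\lan y\ran^{-\nu}.
\]
Square and integrate over $0\le t\le T$. The integral of $\|\xi_T(y+T-t)\|^2$ is at most $\|N^{1/2}\psi_T\|^2\lesssim T^{2/3}$.

(iii) By \eqref{pull}, for any projection $q\le\one_{<R}$, including $q=0$,
\[
\|(\one_{<R}-q)\ba\psi_t\|\le\|\one_{<R-t}\ba\psi\|+C\int_0^\infty\tn{(\one_{<R}-q)e^{-is\om}f}\,ds .
\]
The first term tends to $0$ as $t\to\infty$. By \eqref{decay}, the integrand is at most $C_R\lan s\ran^{-1/2-\nu}$, which is integrable. Being Bochner square integrable, $f$ is a $\tn\cdot$-limit of finite sums $\sum h_i\otimes D_i$, with $h_i\in\fh^e$ and $D_i$ bounded. So the integrand tends to $0$ for each $s$ as $q$ increases to $\one_{<R}$. Dominated convergence completes the proof.
\end{proof}

\section{The second propagation estimate}\label{sec:second}

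Let $M=H-H_f$, and let $\cB_r$ be the unit ball of the algebra $\one\otimes\cB(\cF_{>r})$ on $\cH^e$. For fixed $\psi\in\cD$ and $u\in D(H)$, put
\[
d_r(u)=\sup_{t\ge0}\ \sup_{B\in\cB_r}\big|\lan Mu,B\psi_t\ran-\lan u,BM\psi_t\ran\big| .
\]
This is a seminorm on $D(H)$. It is non-increasing in $r$, and $d_r(u)\lesssim\|(H+i)u\|$.

\begin{theorem}\label{thm:huygens}
Let $\psi\in\cD$ and $u\in D(H)$. Then $d_r(u)\to0$ as $r\to\infty$. If also $u\in D(\eta^{-2})\cap D(N^{1/2})$, then $d_r(u)\lesssim r^{-1-\delta}$, where $\delta=\min(\nu-\frac12,\frac18)>0$.
\end{theorem}

In case (L) we need the following bound. It says that the tail of the interaction is as small as it would be if the number of photons were bounded.

\begin{lemma}\label{lem:soft}
In case {\rm(L)}, for $\psi\in\cD$, we have $\sup_{t\ge0}\|\eta^2\phi(g_r)\psi_t\|\lesssim r^{-1/2-\nu}$.
\end{lemma}

\begin{proof}
We have $\eta^2\phi(g_r)=a((g\eta^2)_r)+a^*((\eta^2g)_r)$. So it suffices to bound $a(\gamma)\psi_t$ and $a^*(\gamma)\psi_t$, where $\gamma$ is the tail of a symbol of order $\nu$, written in the variable $\zeta=(y,\sigma)$.

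By \eqref{transport}, $\xi_t=\xi^1+\p_y\beta$, where $\xi^1=e^{-itH}\xi_0(\cdot-t)$ and
\[
\beta(y)=-i\int_0^te^{-isH}\big(\check F(y-s)-\check F(-s)\big)w(t-s)\,ds .
\]
Let $y\ge1/2$. By \eqref{decay}, the region $s\le2y$ contributes $O(y^{1-\nu})$. For $s>2y$ the integrand is $O(ys^{-1-\nu})$. Hence $\|\beta(y)\|\lesssim y^{1-\nu}$, uniformly in $t$. Put
\[
\gamma_1=\gamma,\qquad\gamma_2=-y^2\p_y\gamma,\qquad\xi^2=y^{-2}\one_{>r/2}\,\beta .
\]
Then $\|\xi^1\|=\|N^{1/2}\psi\|$ and $\|\xi^2\|\lesssim r^{-1/2-\nu}$. By \eqref{tail},
\begin{equation}\label{pairs}
\tn{\gamma_i}\,\|\xi^i\|\lesssim r^{-1/2-\nu},\qquad i=1,2.
\end{equation}
An integration by parts gives
\[
a(\gamma)\psi_t=\int\gamma^*\xi_t\,d\zeta=\sum_i\int\gamma_i^*\xi^i\,d\zeta .
\]
There are no boundary terms, since $\gamma$ vanishes for $y\le r/2$ and is $O(y^{-1-\nu})$. Now \eqref{pairs} bounds $a(\gamma)\psi_t$. Next, the commutation relations give
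\[
\|a^*(\gamma)\psi_t\|^2=\|\gamma\psi_t\|^2+\iint\lan\gamma(\zeta)\xi_t(\zeta'),\gamma(\zeta')\xi_t(\zeta)\ran\,d\zeta\,d\zeta' .
\]
The first term is $O(r^{-1-2\nu})$. After integration by parts in $y$ and in $y'$, the double integral becomes
\[
\sum_{i,j}\iint\lan\gamma_i(\zeta)\xi^j(\zeta'),\gamma_j(\zeta')\xi^i(\zeta)\ran\,d\zeta\,d\zeta' .
\]
By the Cauchy--Schwarz inequality, each term is at most $\tn{\gamma_i}\|\xi^j\|\tn{\gamma_j}\|\xi^i\|$. By \eqref{pairs}, this is $O(r^{-1-2\nu})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:huygens}]
In case (L), the tail of the unweighted function $g$ satisfies
\[
\tn{g_r}+\tn{\om^{-1}g_r}\lesssim\tn g+\tn{\om^{-1}g}<\infty ,
\]
because $\mu>-1/2$. Hence $\sup_r\tn{g_r}_\om<\infty$.

In both cases, let $M^<$ be obtained from $M$ by subtracting from each coupling function its tail. Put $M_r=M-M^<$. Let $u,v\in D(H)$, with compact support in $X$ in case (Q). We claim that
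\begin{equation}\label{local}
\lan Mu,Bv\ran-\lan u,BMv\ran=\lan M_ru,Bv\ran-\lan u,BM_rv\ran,\qquad B\in\cB_r .
\end{equation}
Both sides are linear and weakly continuous in $B$. By irreducibility of the Fock representation, it suffices to take $B=W(h)$, with $\check h$ in the algebraic tensor product of $C_0^\infty(r,\infty)$ and $L^2(S)$. Such a $B$ preserves $D(H_p)\cap D(\dG(|\om|))$ and supports in $X$. It commutes with the symmetric operator $M^<$, whose coupling functions are supported in $y\le r$. This proves \eqref{local}.

\emph{Case} (L). Here $M_r=\phi(g_r)$. Since $B$ commutes with $\eta$, for any $u'\in D(\eta^{-2})$ the right side of \eqref{local} with $v=\psi_t$ is bounded by
\[
\|\eta^2\phi(g_r)u\|\,\|\eta^{-2}\psi_t\|+\|\eta^{-2}u'\|\,\|\eta^2\phi(g_r)\psi_t\|+\|u-u'\|\,\|\phi(g_r)\psi_t\| .
\]
By \eqref{std} and \eqref{tail}, the first term is $O(r^{-\nu})$. It is $O(r^{-1/2-\nu})$ if $u\in D(N^{1/2})$. The second term is $O(r^{-1/2-\nu})$ by Lemma \ref{lem:soft}. The third is $O(\|u-u'\|)$, uniformly in $r$ and $t$. Letting $r\to\infty$ and then $u'\to u$ proves the first assertion. Taking $u'=u$ proves the second.

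\emph{Case} (Q). Expanding the squares gives
\[
M_r=\phi(G_{0,r})+\sum_{l\ge1}\Big(2\phi(G_{l,r})\Pi_l-i\phi(\p_lG_{l,r})+2i\operatorname{Im}\lan G_l,G_{l,r}\ran-\phi(G_{l,r})^2\Big).
\]
By \eqref{std} and the last assertion of Lemma \ref{lem:tail},
\[
\|\lan X\ran^{-4}M_rv\|+\|M_r\lan X\ran^{-4}v\|\lesssim r^{-9/8}\|(H_0+1)v\| .
\]
Since $B$ commutes with $X$, the left side of \eqref{local} is at most
\[
Cr^{-9/8}\|(H_0+1)u\|\,\|(H_0+1)\lan X\ran^4v\|.
\]
The support condition is removed by smooth cutoffs in $|X|$, which converge strongly on $D(H_0)$. Together with \eqref{weight}, this gives $d_r(u)\lesssim r^{-9/8}$ for every $u\in D(H)$.
\end{proof}

For $u\in\cH^e$, let $u^R=\Gamma(\one_{<R})u$, regarded as a vector in $\cH_{<R}$. Define the partial inner product $C_R(u,v)\in\cF_{>R}$ by
\[
\lan\Xi,C_R(u,v)\ran=\lan u^R\otimes\Xi,v\ran,\qquad\Xi\in\cF_{>R}.
\]

\begin{corollary}[Huygens principle]\label{cor:huygens}
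For $\psi\in\cD$, $u\in D(H)$, $R\ge1$ and $s,t\ge0$,
\[
\big\|e^{isH_f}C_{R+s}(u_s,\psi_{t+s})-C_R(u,\psi_t)\big\|\le\int_0^sd_{R+\tau}(u_\tau)\,d\tau .
\]
\end{corollary}

\begin{proof}
Let $\Xi\in\cF_{>R}$ be a unit vector. Put $B=\one\otimes|\Om\ran\lan\Xi|\in\cB_R$ and $B_s=e^{-isH_f}Be^{isH_f}$. Since $e^{-isH_f}$ is translation by $s$, we have $B_s\in\cB_{R+s}$ and
\[
\lan u_s,B_s\psi_{t+s}\ran=\lan e^{-isH_f}\Xi,C_{R+s}(u_s,\psi_{t+s})\ran .
\]
The derivative of the left side in $s$ is $i\lan Mu_s,B_s\psi_{t+s}\ran-i\lan u_s,B_sM\psi_{t+s}\ran$. Its modulus is at most $d_{R+s}(u_s)$.
\end{proof}

\section{Proof of Theorem \ref{thm:ac}}\label{sec:ac}

\subsection{Wave operators}
We need the wave operators for all localized eigenvectors, whatever their eigenvalue. We therefore recall the standard construction by Cook's method.

\begin{lemma}\label{lem:wave}
For localized eigenvectors of $H$, the limits \eqref{wave} exist. They define bounded operators satisfying \eqref{iso}.
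\end{lemma}

\begin{proof}
Let $h\in\fh_0$. Then $W(h)$ preserves $D(H)$, and
\[
W(h)^*\phi(f)W(h)=\phi(f)+c(f,h),\qquad c(f,h)=i\int(f^*h-f\bar h).
\]
Thus $[M,W(h_t)]=W(h_t)T_t$. In case (L), $T_t=c(g,h_t)$. In case (Q),
\[
T_t=c_0+\sum_l(2c_l\Pi_l-i\p_lc_l+c_l^2),\qquad c_l=c(G_l,h_t).
\]
Two integrations by parts in $\om$ give $\|c(f,h_t)\eta^2\|\lesssim\lan t\ran^{-2}$ for each coupling function $f$ that occurs. Using \eqref{weight} in case (Q), we get $\|T_t\Phi\|\lesssim\lan t\ran^{-2}$. The limit \eqref{wave} exists because
\begin{equation}\label{cook}
\frac d{dt}e^{it(H-E)}W(h_t)\Phi=ie^{it(H-E)}W(h_t)T_t\Phi .
\end{equation}
It then exists for all $h\in\fh$, since $h\mapsto W(h_t)\Phi$ is continuous uniformly in $t$. This continuity is clear for vectors in $D(N^{1/2})$ and follows for all vectors by density.

Since $h_t\to0$ weakly, $W(h_t)\to e^{-\|h\|^2/2}$ weakly, as one checks on coherent vectors. By the Weyl relations,
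\[
\lan W(h_t)\Phi,W(h'_t)\Phi'\ran\to\lan\Phi,\Phi'\ran\lan W(h)\Om,W(h')\Om\ran .
\]
This gives boundedness and the first identity in \eqref{iso}. The second follows by shifting $t$ in \eqref{wave}.
\end{proof}

\subsection{The time-averaged state}
Fix $\psi\in\cD$ with $\|\psi\|=1$. For $T\ge1$ put $R_T=T^{1/4}$, and define a density matrix on $\cH^e=\cH_{<R_T}\otimes\cF_{>R_T}$ by
\[
\rho_T=\Big(\frac1T\int_0^T\Tr_{\cF_{>R_T}}|\psi_t\ran\lan\psi_t|\,dt\Big)\otimes|\Om\ran\lan\Om| .
\]

\begin{proposition}\label{prop:rho}
There is a sequence $T_n\to\infty$ such that $\rho_{T_n}$ converges in trace norm to a density matrix $\rho$. It is supported on $\cH$ and has the form
\[
\rho=\sum_jp_j|\Phi_j\ran\lan\Phi_j|,\qquad p_j>0,\quad\sum_jp_j=1,
\]
where the $\Phi_j$ are orthonormal eigenvectors of $H$ that belong to $\cD$.
\end{proposition}

\begin{proof}
\emph{Step 1: compactness.} Integrate Proposition \ref{prop:first}(ii) over $R<y<R_T$. Since $R_TT^{-1/3}\to0$ and $2\nu>1$,
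\begin{equation}\label{far}
\limsup_{T\to\infty}\Tr\rho_T\,\dG(\one_{>R})\lesssim R^{1-2\nu}.
\end{equation}
Together with Proposition \ref{prop:first}(iii), this gives $\limsup_T\Tr\rho_TN<\infty$.

For $\e>0$, write
\[
\psi_t=\big[\eta^{-1}\one(\eta\ge\e)\,\eta(H_p+i)^{-1}\big](H_p+i)\psi_t+\big[\eta\one(\eta<\e)\big]\eta^{-1}\psi_t .
\]
The first bracket is compact on $\cH_p$, and the second has norm at most $\e$. The vectors on which they act are bounded in $t$. Hence $\sup_t\|(1-P_p)\psi_t\|$ can be made arbitrarily small with a finite rank projection $P_p$ on $\cH_p$.

Let $q\le\one_{<R}$ have finite rank. The finite rank projection $P=P_p\otimes\Gamma(q)\one(N\le m)$ satisfies
\[
1-P\le(1-P_p)+\dG(\one_{>R})+\dG(\one_{<R}-q)+N/m .
\]
Choose first $P_p$, $m$ and $R$, and then $q$ from Proposition \ref{prop:first}(iii). In this way $\limsup_T\Tr\rho_T(1-P)$ becomes arbitrarily small. Since $\|\rho_T-P\rho_TP\|_1\le2(\Tr\rho_T(1-P))^{1/2}$, a diagonal argument yields a sequence $\rho_{T_n}$ that converges in trace norm. Its limit $\rho$ is a density matrix. By lower semicontinuity,
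\begin{equation}\label{moments}
\Tr\rho N<\infty,\qquad\Tr\rho\,\eta^{-2m}<\infty,
\end{equation}
with $m$ as in the definition of localized vectors.

\emph{Step 2: $\rho$ is supported on $\cH$.} Let $h\in\fh^e$ be smooth in $\om$, with compact support in $\om<0$. Then $a(h)\psi_t=0$, so $a(\one_{<R_T}h)\psi_t=-a(\one_{>R_T}h)\psi_t$. Since $\check h$ decays rapidly, Proposition \ref{prop:first}(i) gives
\[
\Tr\rho_T\,a^*(h)a(h)\lesssim\|\one_{>R_T}h\|^2\,T^{2/3}\to0 .
\]
Hence $\Tr\rho\,a^*(h)a(h)=0$. Summing over a basis of such $h$ gives $\Tr\rho\,\dG(\one_{\om<0})=0$.

\emph{Step 3: $\rho$ is stationary.} For $u\in\cH$, let $\pi_R(u)=|u^R\ran\lan u^R|\otimes\one$ on $\cH_{<R}\otimes\cF_{>R}$. We have $\lan v,\pi_R(u)v\ran=\|C_R(u,v)\|^2$. Therefore
\begin{equation}\label{avg}
\Tr\rho\,\pi_R(u)=\lim_{n\to\infty}\frac1{T_n}\int_0^{T_n}\|C_R(u,\psi_t)\|^2dt .
\end{equation}
Since $\Gamma(\one_{<R})\to1$ strongly, $\pi_R(u)\to|u\ran\lan u|$ strongly. Thus
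\begin{equation}\label{limR}
\lim_{R\to\infty}\Tr\rho\,\pi_R(u)=\lan u,\rho u\ran .
\end{equation}
Let $u\in D(H)$ and $s>0$. A shift of $t$ by $s$ does not change the limit in \eqref{avg}. So Corollary \ref{cor:huygens} gives
\[
\big|\Tr\rho\,\pi_{R+s}(u_s)-\Tr\rho\,\pi_R(u)\big|\le2\|u\|\int_0^sd_R(u_\tau)\,d\tau .
\]
The right side tends to $0$ as $R\to\infty$, by Theorem \ref{thm:huygens} and dominated convergence. By \eqref{limR}, $\lan u_s,\rho u_s\ran=\lan u,\rho u\ran$. Hence $\rho$ commutes with $e^{-isH}$.

The eigenspaces of $\rho$ with nonzero eigenvalue are finite dimensional and invariant under $e^{-isH}$. They are therefore spanned by eigenvectors of $H$. By \eqref{moments}, these eigenvectors lie in $\cD$.
\end{proof}

\subsection{Asymptotic completeness}
Let $\psi$ and $\rho$ be as above, and let $\Phi\in\cD$ satisfy $H\Phi=E\Phi$. We claim that
\begin{equation}\label{key}
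\lan\Phi,\rho\Phi\ran\le\|(\Om^+_\Phi)^*\psi\|^2 .
\end{equation}

Let $\Xi=W(h)\Om$ with $h\in\one_{>R}\fh^e$, and let $v\in\cH$. Write $h=h^++h^-$ according to the sign of $\om$. Since $h_s$ is supported in $y>R+s$,
\[
\lan\Xi,e^{isH_f}C_{R+s}(\Phi_s,v_s)\ran=\lan e^{-isE}W(h_s)\Phi^{R+s},v_s\ran .
\]
As $s\to\infty$, we have $\Phi^{R+s}\to\Phi$. Moreover, since $\Phi$ and $v_s$ lie in $\cH$,
\[
\lan W(h_s)\Phi,v_s\ran=e^{-\|h^-\|^2/2}\lan W(h^+_s)\Phi,v_s\ran .
\]
Finally, $\Gamma(\one_{\om>0})\Xi=e^{-\|h^-\|^2/2}W(h^+)\Om$. Hence, by \eqref{wave},
\[
\lim_{s\to\infty}\lan\Xi,e^{isH_f}C_{R+s}(\Phi_s,v_s)\ran=\lan\Om^+_\Phi\Gamma(\one_{\om>0})\Xi,v\ran .
\]
By linearity and density, this holds for every $\Xi\in\cF_{>R}$.

Now take $v=\psi_t$ and let $s\to\infty$ in Corollary \ref{cor:huygens}. We have $d_r(\Phi_\tau)=d_r(\Phi)\lesssim r^{-1-\delta}$ by Theorem \ref{thm:huygens}. Therefore, for all $t\ge0$,
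\[
\|C_R(\Phi,\psi_t)\|\le\|(\Om^+_\Phi)^*\psi_t\|+CR^{-\delta}=\|(\Om^+_\Phi)^*\psi\|+CR^{-\delta}.
\]
The equality follows from \eqref{iso}. Insert this bound in \eqref{avg} and use \eqref{limR}. This proves \eqref{key}.

Apply \eqref{key} to the vectors $\Phi_j$ of Proposition \ref{prop:rho}. The $\Om^+_{\Phi_j}$ are isometries with orthogonal ranges, so
\[
1=\sum_jp_j\le\sum_j\|(\Om^+_{\Phi_j})^*\psi\|^2\le\|\psi\|^2=1 .
\]
Hence
\begin{equation}\label{span}
\psi\in\bigoplus_j\Ran\Om^+_{\Phi_j},\qquad\text{with all }\Phi_j\in\cD .
\end{equation}
If $\psi\in\cH_\Sigma$, then \eqref{iso} gives $(\Om^+_{\Phi_j})^*\psi\in\Ran\one(E_j+H_f<\Sigma)$. In particular, eigenvalues $E_j\ge\Sigma$ do not contribute. On each eigenspace, the map $\Phi\mapsto\Om^+_\Phi$ is linear and isometric. So $\psi$ belongs to the right side of \eqref{AC}, for any choice of the maximal orthonormal family there.

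Since $\cD\cap\cH_\Sigma$ is dense in $\cH_\Sigma$, this proves one inclusion in \eqref{AC}. The other follows from \eqref{iso}. Thus \eqref{AC} holds for the classes (L) and (Q). By Appendix \ref{app:PF}, it holds for (QED). Finally, \eqref{AC2} follows from \eqref{AC} and Lemma \ref{lem:finite}, since the vectors $a^*(h_1)\cdots a^*(h_m)\Om$ with $h_i\in\fh_0$ span a dense subspace of $\cF$. \qed

\section{Proofs of Theorems \ref{thm:N} and \ref{thm:nelson}}\label{sec:other}

\begin{proof}[Proof of Theorem \ref{thm:N}]
Here $J=g$ is bounded, so \eqref{pull} extends to all $v\in D(N^{1/2})$. Let $\varphi\in C_0^\infty(-\infty,\Sigma)$ be supported below some $E'<\Sigma$. By Fourier inversion,
\[
\ba\varphi(H)v=\varphi(H+\om)\ba v+O(\|v\|).
\]
The vector $\varphi(H)v$ satisfies \eqref{J} with $\sup_t\|w(t)\|\lesssim\|v\|$. Since $\|\check f\|$ is integrable in $y$, Young's inequality bounds the corresponding integral in \eqref{pull} by $C|t|^{1/2}\|v\|$. As $\om\ge0$ on $\fh$, we obtain
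\begin{equation}\label{half}
\|N^{1/2}e^{i\tau H}\varphi(H)v\|\lesssim\|\one(H\le E')\ba v\|+\lan\tau\ran^{1/2}\|v\| .
\end{equation}

By \eqref{span}, a dense subspace of $\cH_\Sigma$ is spanned by the vectors $\psi=\varphi(H)\Om^+_\Phi W(h)\Om$, where $h\in\fh_0$, $\Phi\in\cD$ and $H\Phi=E\Phi$. By \eqref{cook},
\[
\psi_t=e^{-itE}\varphi(H)W(h_t)\Phi+i\int_t^\infty e^{-isE}e^{i(s-t)H}\varphi(H)\,T_sW(h_s)\Phi\,ds .
\]
Here $T_s=c(g,h_s)$ is a self-adjoint operator on $\cH_p$, and $\|T_s\eta^2\|\lesssim\lan s\ran^{-2}$. It commutes with $\ba$ and with $W(h_s)$. By \eqref{eta}, both $\|T_s\Phi\|$ and $\|\one(H\le E')T_s\|$ are $O(\lan s\ran^{-2})$. Also $\|\ba W(h_s)\Phi\|\le\|N^{1/2}\Phi\|+\|h\|\|\Phi\|$. Hence \eqref{half} gives, for $t\ge0$,
\[
\|N^{1/2}\psi_t\|\lesssim1+\int_t^\infty\lan s-t\ran^{1/2}\lan s\ran^{-2}ds\lesssim1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nelson}]
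Let $z_\e=(1-\chi(\om/\e))z$ and $D_\e=W(i(z-z_\e))$, so that $D_\e^*a(k)D_\e=a(k)-z(k)+z_\e(k)$. We also put $z_\infty=z$ and $D_\infty=1$. As $\e\to0$, we have $\tn{\om z_\e}_\om\lesssim\e^{1/2}$ and
\begin{equation}\label{small}
D_\e^*HD_\e=\Hr+\phi(\om z_\e)+O(\e),\qquad D_\e H_fD_\e^*=\Hv-\phi(\om z_\e)+O(\e).
\end{equation}
Since $D_\e$ commutes with $X$, the first identity shows that $H$ and $\Hr$ have the same ionization threshold. The operator $\Hr$ is of class (Q), with $G_0=g-g_0$ and $G_l=b_l=0$ for $l\geq1$. Indeed, the symbol bound follows from \eqref{elem} below, and \cite[Theorem 1]{Gr} gives \eqref{exp} for $\Hr$. So \eqref{AC} holds for $\Hr$. In the rest of this proof, $\Om^+_\Phi$ denotes the wave operators of $\Hr$.

Let $Y_\e(t)=e^{-it\Hv}D_\e e^{itH_f}$. It satisfies
\[
Y_\e(t)^*a(k)Y_\e(t)=a(k)-z(k)+e^{-it\om}z_\e(k),
\]
so it is a Weyl operator up to a phase. It preserves $D(H_0)$, and on that domain
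\begin{equation}\label{Z}
\frac d{dt}e^{itH}Y_\e(t)e^{-it\Hr}=ie^{itH}Y_\e(t)Z_te^{-it\Hr},\qquad Z_t=2\operatorname{Re}\lan g-g_0,e^{-it\om}z_\e\ran .
\end{equation}
In the radial representation, $\lan X\ran^{-2}\overline{(g-g_0)}\,z_\e$ is a symbol of order $1$, hence of order $3/4$. So $|Z_t|\le C_\e\lan X\ran^2\lan t\ran^{-7/4}$, by \eqref{decay}.

Take $\e=\infty$. Then \eqref{Z} and \eqref{cook} give the existence of $\Om^{\rm mod}_j$. Since $Y(t)$ is unitary, isometry and orthogonality follow as in Lemma \ref{lem:wave}. For the intertwining, note that $Y(t)W(h_t)=e^{-it\Hv}W(h)e^{itH_f}$. For fixed $s$, the operator $e^{-is\Hv}W(h)e^{isH_f}$ is a multiple of a Weyl operator, and it maps $\Om$ to $e^{-is\Hv}W(h)\Om$. Shifting $t$ by $s$ in the limit therefore gives $e^{-isH}\Om^{\rm mod}_j=\Om^{\rm mod}_je^{-is(E_j+\Hv)}$.

Now let $\psi\in\Ran\one(H\le E)$ with $E<\Sigma$. By \eqref{exp} and the adjoint of \eqref{Z}, the limit
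\[
\psi^\e=\lim_{t\to\infty}e^{it\Hr}Y_\e(t)^*\psi_t
\]
exists. It satisfies $\lan\psi^\e,e^{-is\Hr}\psi^\e\ran=\lim_t\lan\psi_t,Y_\e(t)Y_\e(t+s)^*\psi_{t+s}\ran$, where
\[
Y_\e(t)Y_\e(t+s)^*=e^{-it\Hv}\big(e^{-isD_\e H_fD_\e^*}e^{is\Hv}\big)e^{it\Hv}.
\]
Use \eqref{small}, Duhamel's formula and $\sup_t\|\Hv\psi_t\|<\infty$. This gives
\[
\lan\psi^\e,e^{-is\Hr}\psi^\e\ran=\lan\psi,e^{-isH}\psi\ran+O(|s|\e^{1/2}).
\]
By L\'evy's continuity theorem, the spectral measure of $\psi^\e$ for $\Hr$ converges weakly to that of $\psi$ for $H$. Hence $\one(\Hr\ge\Sigma)\psi^\e\to0$ as $\e\to0$.

By \eqref{AC} for $\Hr$, the vector $\psi^\e$ lies within $o(1)$ of a finite linear combination of vectors $\Om^+_{\Phi_j}W(h)\Om$. Apply the unitary operator $e^{itH}Y_\e(t)e^{-it\Hr}$ and let $t\to\infty$. Then $\psi^\e$ is sent to $\psi$, and $\Om^+_{\Phi_j}W(h)\Om$ is sent to $\Om^{\rm mod}_jD_\e W(h)\Om$. Letting $\e\to0$, we conclude that $\psi\in\bigoplus_j\Ran\Om^{\rm mod}_j$. Density and the intertwining relation complete the proof.
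\end{proof}

\appendix
\section{The gauge transformation}\label{app:PF}

We reduce (QED) to class (Q) by a version of Sigal's generalized Pauli--Fierz transformation \cite{Si}. Let
\[
U=W(f_X),\qquad f_X(k,\lambda)=\kappa(|k|)|k|^{-1}\sum_j\sin\big(|k|^{1/2}\varepsilon_\lambda\cdot x_j\big).
\]
The function $f_X$ is real, symmetric in the $x_j$, and bounded in $\fh$ uniformly in $X$. We have
\begin{gather*}
U(-i\p_l)U^*=-i\p_l-\phi(\p_lf_X),\qquad U\phi(h)U^*=\phi(h)-2\operatorname{Im}\lan f_X,h\ran,\\
UH_fU^*=H_f-\phi(i\om f_X)+\lan f_X,\om f_X\ran .
\end{gather*}
The norms $\tn\cdot_\om$ of $\om f_X$, $\p_lf_X$ and $\p_l^2f_X$ are finite. So $UH_0U^*$ and $U^*H_0U$ are $H_0$-bounded, by \eqref{std}. Hence $U$ maps $D(H_0)$ onto itself.

It follows that $\tilde H=UHU^*$ has the form (Q). The potential $V$ is changed by a bounded matrix function, and for $l=(j,m)$,
\begin{align*}
b_l&=-2\operatorname{Im}\lan f_X,G_{x_j,m}\ran,\\
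G_l&=\kappa|k|^{-1/2}\varepsilon_{\lambda,m}\big(e^{-ik\cdot x_j}-\cos(|k|^{1/2}\varepsilon_\lambda\cdot x_j)\big),\\
G_0&=-i\om f_X-i\sum_j\vec\sigma_j\cdot(k\times G_{x_j}).
\end{align*}
The unweighted bounds required in (Q) are immediate. For the symbol bounds, note that for $j\le2$ and real $\theta$,
\begin{equation}\label{elem}
|(\theta\p_\theta)^j(e^{i\theta}-1)|\lesssim|\theta|+\theta^2,\qquad|(\theta\p_\theta)^j(\cos\theta-1)|\lesssim\theta^2 .
\end{equation}
Apply the first bound with $\theta=-k\cdot x_j$, and both bounds with $\theta=|k|^{1/2}\varepsilon_\lambda\cdot x_j$. Recall also the factor $\om$ in the radial representation. This shows that $\lan X\ran^{-2}G_0$, $\lan X\ran^{-2}G_l$ and $\lan X\ran^{-2}\p_lG_l$ obey the bounds for symbols of order $3/2$. They are norm continuous functions of $(k,\varepsilon_\lambda)$, hence Bochner measurable. The last condition in (Q) follows from \eqref{exp}, because $U$ commutes with $X$.

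Finally, $UW(h_t)U^*=e^{-2i\operatorname{Im}\lan f_X,h_t\ran}W(h_t)$. The phase tends to $1$ for each $X$, hence strongly. So the wave operators of $H$ and $\tilde H$ are related by $\Om^+_\Phi=U^*\tilde\Om^+_{U\Phi}$. Thus \eqref{iso} and \eqref{AC} pass from $\tilde H$ to $H$.

\section{Technicalities}

\begin{lemma}\label{lem:weight}
In case {\rm(Q)}, every localized vector $u$ satisfies \eqref{weight}.
\end{lemma}

\begin{proof}
We have $Hu=\varphi(H)u$ for some $\varphi\in C_0^\infty(\R)$. By Fourier inversion, $\lan X\ran^mHu_t$ is therefore bounded in $t$ for every $m$. We argue by induction on $m$, the case $m=0$ being clear. With $\Lambda=\lan X\ran^m(1-\chi(|X|/L))$ and $L\geq1$,
\[
H\Lambda u_t=\Lambda Hu_t+\sum_l\big(-2i\Pi_l(\p_l\Lambda)+\p_l^2\Lambda\big)u_t .
\]
The functions $\lan X\ran^{1-m}\p_l\Lambda$ are bounded in $C^1$, uniformly in $L$. By the induction hypothesis, the right side is bounded uniformly in $L$ and $t$. Let $L\to\infty$.
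\end{proof}

\begin{lemma}\label{lem:finite}
Let $H$ be given by {\rm(L)} or {\rm(QED)}, and let $H\Phi=E\Phi$ with $E<\Sigma$. For $h_1,\dots,h_m\in\fh_0$,
\[
\lim_{t\to\infty}e^{it(H-E)}a^*(h_{1,t})\cdots a^*(h_{m,t})\Phi=\Om^+_\Phi a^*(h_1)\cdots a^*(h_m)\Om .
\]
\end{lemma}

\begin{proof}
The operator $H(\theta)=e^{i\theta H_f}He^{-i\theta H_f}$ arises from $H$ by multiplying the coupling functions by $e^{i\theta\om}$. By \eqref{std} and the ultraviolet decay, it depends smoothly on $\theta$ as a bounded operator $D(H)\to\cH$. For large $c$, the vector $\Phi(\theta)=e^{i\theta H_f}\Phi$ solves
\[
\Phi'(\theta)=i(E+c)H_f(H(\theta)+c)^{-1}\Phi(\theta).
\]
This equation has smooth bounded coefficients. So $\Phi(\theta)$ is smooth, that is, $\Phi\in D(H_f^m)$ for all $m$.

For $h\in\fh_0$, the standard bound $\|\phi(h_t)^m(H_f+1)^{-m/2}\|\le C_{m,h}$ holds uniformly in $t$ (see \cite{FGS1}). The functions $s\mapsto e^{it(H-E)}e^{is\phi(h_t)}\Phi$ therefore have uniformly bounded derivatives of each order. They converge pointwise as $t\to\infty$, so all their derivatives converge too. At $s=0$ this gives
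\[
e^{it(H-E)}\phi(h_t)^m\Phi\to\Om^+_\Phi\phi(h)^m\Om .
\]
Replace $h$ by $e^{i\theta}h$ and take the $m$-th Fourier coefficient in $\theta$. This proves the lemma when all the $h_i$ are equal. The general case follows by polarization.
\end{proof}

\end{document}
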